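# Asymptotic completeness for convex anharmonic crystals coupled to massive Bose fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an infinite lattice of quantum oscillators with harmonic nearest-neighbour coupling and a convex on-site potential of polynomial growth. Each site is coupled to a massive Bose field satisfying a Wiener condition.

We construct the asymptotic fields in the infinite-volume ground state representation and prove their *asymptotic completeness*, at all energies and with no smallness assumption. The ground state is the only asymptotic vacuum, so the Hamiltonian is unitarily equivalent to a free Fock Hamiltonian. In particular, a convex function of finitely many smeared Klein–Gordon fields satisfying the Wiener condition produces no excited bound state, whatever its strength.

## 1 Introduction

### 1.1 Introduction

The scattering theory of massive bosons is well understood when the interaction is localized in space. For Pauli–Fierz Hamiltonians [DG1], space-cutoff $P(\varphi)_2$ models [DG2] and an abstract class of Wick polynomial interactions [GP], asymptotic completeness holds at any coupling. It takes the form
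$$H\simeq H|_{\mathcal H_{\rm pp}}\otimes 1+1\otimes \mathrm d\Gamma(\omega).$$
These results leave two problems open.

The first is to treat *infinitely extended* interactions. The available theorems concern sectors with two or three particles [SZ], [CD], [GS], [DM], or integrable and wedge-local models with an explicit $S$-matrix [Le], [DT]. The status of the problem is discussed in [BD, Sect. 7] and [BDN, Sect. 7.2].

The second is to determine $\mathcal H_{\rm pp}$, and in particular to decide when $H$ is unitarily equivalent to the free Hamiltonian. This question goes back to Friedrichs [Fr]. The Mourre estimate does not exclude embedded eigenvalues, and they can occur [Si]. For non-quadratic interactions, equivalence with the free dynamics has been proved under smallness assumptions: for locally interacting fermions [BM], for small perturbations of a harmonic oscillator coupled to a field [Ma], [Sp], and for the massless spin-boson model [DGK], [FS].

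We solve both problems for a class of models with *convex* interactions. The formal Hamiltonian is
$$H=\tfrac12\langle\pi,\pi\rangle+\tfrac12\langle\varphi,\omega^2\varphi\rangle+\sum_{j\in\mathbb Z^\nu}F(X_j)+\frac J2\sum_{\langle i,j\rangle}|X_i-X_j|^2 .\tag{1.1}$$
Here $\varphi=(\varphi_j)$ is a family of Bose fields of mass $m>0$, and $X_j\in\mathbb R^n$ is a finite set of coordinates of $\varphi_j$. Thus $X_j$ is an oscillator, and the other modes of $\varphi_j$ form its bath, as in [CL]. The potential $F$ is convex and $J\ge0$. The spectral density of the bath does not vanish above $m$. This is the *Wiener condition* of the classical theory of radiation damping [KSK].

Our main result is that the asymptotic fields of (1.1) act irreducibly, with the ground state as their vacuum. The typical example is the lattice $\lambda X^4$ model with a Klein–Gordon string attached to each site, for any $\lambda,J\geq 0$. To our knowledge, completeness at all energies and couplings was not known for any infinitely extended boson model with a quartic interaction. The result is also new for $\nu=0$, where it excludes embedded eigenvalues.

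We use the formulation of scattering theory of [DG1], [DG2], [GP]: construct asymptotic Weyl operators, then identify their vacua. The second step needs a different method, because local compactness is lost in infinite volume.

Write the ground state as $\mathrm e^{-U}$, and let $L$ be the Hamiltonian in the ground state representation. The gradient intertwines $L$ with $T=L+U''$, the Witten Laplacian on one-forms (see [HS], [BGL]). We view $T$ as the Hamiltonian of *one* boson in the environment formed by all the others, and compare it with $T_0=L+\omega$.

The Brascamp–Lieb theorem [BL] bounds $U''$ from above and below. We turn these bounds into a sign condition for a boundary value problem on a Euclidean half-line, with a Robin boundary condition depending on $L$. The Robin Laplacian has at most one negative eigenvalue, and the Wiener condition controls the corresponding mode. The argument resembles Popov's frequency criterion in control theory [Po]. It gives a Kato smoothness estimate [Ka] for $T$ whose constant depends neither on the potential nor on the volume.

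### 1.2 Plan of the paper

Section 2 recalls some standard facts. The models are defined in Sect. 3, the results are stated in Sect. 4, and examples follow in Sect. 5.

Section 6 contains the consequences of convexity for finite systems. The infinite system is constructed in Sect. 7, and its asymptotic fields and wave operators in Sect. 8. The propagation estimates are proved in Sect. 9 and asymptotic completeness in Sect. 10. Two technical proofs are deferred to the Appendix.

## 2 Auxiliary results

Scalar products are antilinear in the first argument.

### 2.1 Weyl operators

A representation of the CCR over a complex pre-Hilbert space is a family of unitaries with
$$W(h)W(h')=\mathrm e^{-\frac{\mathrm i}2\operatorname{Im}\langle h,h'\rangle}W(h+h').$$
It is *regular* if $W(sh)=\mathrm e^{\mathrm is\Phi(h)}$ with $\Phi(h)$ selfadjoint. One then sets $a(h)=2^{-1/2}(\Phi(h)+\mathrm i\Phi(\mathrm ih))$.

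A *vacuum* is a vector annihilated by all $a(h)$. A normalized vacuum satisfies $\langle\psi,W(h)\psi\rangle=\mathrm e^{-\|h\|^2/4}$ (see [DG2, Sect. 4]). We write $W_{\rm F}$, $\Phi_{\rm F}$ and $\Omega_{\rm F}$ for the Weyl operators, fields and vacuum of the Fock space $\Gamma(\mathfrak h)$.

### 2.2 Log-concave measures

Let $U$ be smooth on a Euclidean space, with $U''\ge m>0$, and let $\mu=\mathrm e^{-2U}\mathrm d\varphi$ be a probability measure. Set $L=-\frac12\Delta+\nabla U\cdot\nabla$, so that $2\langle f,Lg\rangle=\langle\nabla f,\nabla g\rangle$ in $L^2(\mu)$. We use the following facts from [BGL, Chaps. 3–5].

- $L$ is essentially selfadjoint on $C_0^\infty$, and $\mathrm e^{-tL}$ is a Markov semigroup.
- $L\ge m$ on the orthogonal complement of the constants.
- $\|\mathrm e^{-tL}f\|_r\le\|f\|_2$ if $\mathrm e^{2mt}\ge r-1$.
- $\|f-\mu(f)\|_r\le C_{r,m}$ if $f$ is $1$-Lipschitz and $r<\infty$.

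By the first fact, a smooth $f\in L^2(\mu)$ with $Lf\in L^2(\mu)$ belongs to $\mathcal D(L)$. By the third,
$$\|f\|_r\le C_{r,R,m}\|f\|_2,\qquad f\in\operatorname{Ran}1_{[0,R]}(L).\tag{2.1}$$

### 2.3 The Robin Laplacian

Let $\mathcal X=H^1(\mathbb R_+)$, and let $\mathcal X'\supset L^2(\mathbb R_+)$ be its dual. For $\omega>0$ set $e_\omega(\tau)=\mathrm e^{-\omega\tau}$, so that $\|e_\omega\|_{\mathcal X}^2=(1+\omega^2)/2\omega$. Let $R_\infty(\omega)$ be the inverse of $-\partial_\tau^2+\omega^2$ with Dirichlet condition, and set
$$R_\lambda(\omega)=R_\infty(\omega)+(\omega+\lambda)^{-1}|e_\omega\rangle\langle e_\omega|:\ \mathcal X'\to\mathcal X,\qquad\lambda\ne-\omega .\tag{2.2}$$

For $\ell\in\mathbb R$, let $D_\ell$ be the operator with quadratic form $\int|y'|^2+\ell|y(0)|^2$ on $\mathcal X$. Checking the boundary condition $y'(0)=\ell y(0)$ gives $R_\ell(\omega)=(D_\ell+\omega^2)^{-1}$.

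If $\ell\ge0$, then $D_\ell\ge0$. If $\ell<0$, then $\sigma(D_\ell)=\{-\ell^2\}\cup[0,\infty)$, and the eigenprojection $\Pi_\ell$ has kernel $-2\ell\,\mathrm e^{\ell(\tau+\tau')}$.

## 3 Convex oscillator lattices

We now give a meaning to (1.1). Fix integers $n\ge1$ and $\nu\ge0$, and numbers $m>0$ and $J\ge0$.

### 3.1 Hypotheses

The bath is described by a function $\rho$ on $(m,\infty)$ with values in the real symmetric $n\times n$ matrices. We assume:

**(H1)** $\rho$ is continuous, $\rho(\omega)$ is positive definite for every $\omega>m$, and $\int\rho\,\mathrm d\omega=1$.

**(H2)** The function $g(\zeta)=\int\rho(\omega)(\omega^2-\zeta)^{-1}\mathrm d\omega$ extends continuously from $\operatorname{Im}\zeta>0$ to $\operatorname{Im}\zeta\ge0$.

Hypothesis (H2) holds if $\rho$, extended by $0$, is locally Hölder continuous. The two hypotheses imply
$$g(s)=g(s)^*\ge g(0)>0\quad(0\le s\le m^2),\qquad \operatorname{Im}g(\omega^2)=\frac{\pi\rho(\omega)}{2\omega}>0\quad(\omega>m).\tag{3.1}$$
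In particular, $\rho$ is bounded on bounded sets. On the potential we assume:

**(H3)** $F:\mathbb R^n\to\mathbb R$ is convex, and $0\le F(x)\le C(1+|x|)^d$ for some $d\geq2$.

### 3.2 One-particle space

Let $\mathfrak h_0$ be the space of $\mathbb C^n$-valued functions with $\|h\|^2=\int\bar h\cdot\rho h\,\mathrm d\omega<\infty$, and let $\mathfrak h=\ell^2(\mathbb Z^\nu;\mathfrak h_0)$. The one-particle energy is multiplication by $\omega$, and $h_t=\mathrm e^{-\mathrm it\omega}h$. Define
$$\gamma:\mathfrak h\to\ell^2(\mathbb Z^\nu;\mathbb C^n),\qquad(\gamma h)_j=\int\rho h_j\,\mathrm d\omega .$$
Then $(\gamma^*x)_j$ is the constant function $x_j$, and $\gamma\gamma^*=1$. The oscillator coordinates are $X=\gamma\varphi$. For a family $x=(x_j)$ of vectors we write $|x|_1=\sum_j\|x_j\|$.

Let $\mathfrak d$ be the space of $h\in\mathfrak h$ with finitely many nonzero components, each satisfying $\rho h_j\in C_0^\infty((m,\infty))$. By (H1) it is dense. It is invariant under complex conjugation and under smooth functions of $\omega$.

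### 3.3 Hamiltonians

Let $\Lambda_N=\{-N,\dots,N\}^\nu$, with periodic boundary conditions. Divide $[m,m+N)$ into intervals of length $1/N$, and add the interval $[m+N,\infty)$. Let $\omega_N(\omega)$ be the left endpoint of the interval containing $\omega$.

Let $\mathfrak h_N\subset\mathfrak h$ be the finite-dimensional space of functions supported in $\Lambda_N$ and constant on each interval. Let $Q_N$ be its real part and $P_N$ the orthogonal projection onto $\mathfrak h_N$. Then $P_N\to1$ strongly, $[P_N,\omega_N]=0$ and $\gamma P_N=1_{\Lambda_N}\gamma$.

On $L^2(Q_N,\mathrm d\varphi)$ we set
$$H_N=-\tfrac12\Delta+\mathcal V-E_N,\qquad\mathcal V(\varphi)=\tfrac12\langle\varphi,\omega_N^2\varphi\rangle+V(\gamma\varphi),$$
$$V(X)=\sum_{j\in\Lambda_N}F(X_j)+\frac J2\sum_{\langle i,j\rangle\subset\Lambda_N}|X_i-X_j|^2 .$$
The constant $E_N$ is chosen so that $\inf\sigma(H_N)=0$, and $\Psi_N>0$ is the normalized ground state.

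For $q\in\mathfrak h_N$ put $\varphi(q)=q\cdot\varphi$ and $\pi(q)=-\mathrm i\,q\cdot\nabla$. Both are linear in $q$. For $h\in\mathfrak d$ put
$$\Phi_N(h)=\varphi(P_N\omega^{1/2}\operatorname{Re}h)+\pi(P_N\omega^{-1/2}\operatorname{Im}h),\qquad W_N(h)=\mathrm e^{\mathrm i\Phi_N(h)} .$$

Fix a free ultrafilter on $\mathbb N$, and write $\lim_N$ for the limit along it. Every convergent subsequence is covered by some choice of ultrafilter.

**Definition 3.1.** The *infinite system* consists of a Hilbert space $\mathcal H$, a selfadjoint operator $H$, unitaries $W(h)$ for $h\in\mathfrak d$, and a vector $\Psi$ cyclic for the $W(h)$ and $\mathrm e^{\mathrm itH}$, such that
$$\Big\langle\Psi,\prod_{i=1}^kW(h_i)\mathrm e^{-\mathrm it_iH}\,\Psi\Big\rangle=\lim_N\Big\langle\Psi_N,\prod_{i=1}^kW_N(h_i)\mathrm e^{-\mathrm it_iH_N}\,\Psi_N\Big\rangle\tag{3.2}$$
for all $k$, $h_i$ and $t_i$.

These limits are translation invariant, and they determine the system up to unitary equivalence.

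## 4 Results

**Theorem 4.1.** *Assume (H1), (H2) and (H3). Then:*

1. *The infinite system exists, $W$ is a regular representation of the CCR, $H\Psi=0$, and $H\ge m$ on $\Psi^\perp$. If $\nu=0$, then $\mathcal H=\Gamma(\mathfrak h)$, $W=W_{\rm F}$, and up to an additive constant $H$ is the closure of*
$$\mathrm d\Gamma(\omega)+F(X),\qquad X_\alpha=\Phi_{\rm F}(\omega^{-1/2}\gamma^*\mathbf e_\alpha),$$
*where $(\mathbf e_\alpha)$ is the standard basis of $\mathbb R^n$.*

2. *The asymptotic Weyl operators*
$$W^\pm(h)=\operatorname*{s-lim}_{t\to\pm\infty}\mathrm e^{\mathrm itH}W(h_t)\mathrm e^{-\mathrm itH},\qquad h\in\mathfrak d,$$
*exist and form regular representations of the CCR.*

3. *There are **unitary** operators $\Omega^\pm:\Gamma(\mathfrak h)\to\mathcal H$ such that*
$$\Omega^\pm\Omega_{\rm F}=\Psi,\qquad W^\pm(h)=\Omega^\pm W_{\rm F}(h)\Omega^{\pm*},\qquad H=\Omega^\pm\mathrm d\Gamma(\omega)\Omega^{\pm*}.$$

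Part (1) is proved in Lemma 6.1 and Prop. 7.1, part (2) in Prop. 8.1, and part (3) in Prop. 8.3 and Thm. 10.4.

Part (3) is asymptotic completeness. It implies that the scattering operator $\Omega^{+*}\Omega^-$ is unitary. It also implies that $H$ has purely absolutely continuous spectrum $[m,\infty)$ on $\Psi^\perp$.

**Remark 4.2.** Neither convexity nor the Wiener condition can be omitted. Take $\nu=0$, $n=1$ and $F(x)=wx^2/2$. Then $H$ has excited bound states whenever $\omega^2+w\gamma^*\gamma$ is positive and has an eigenvalue. This happens for $-1/g(0)<w<-1/g(m^2)$. It also happens for large $w>0$ if $\rho$ has bounded support.

**Remark 4.3.** For $\nu\ge1$ the theorem holds for every limit point of the finite systems, and we do not discuss uniqueness of the limit. The baths and the mass $m>0$ are both essential to the proof.

## 5 Examples

### 5.1 The quartic crystal with strings

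Let $n=1$. At each site, attach a unit mass of frequency $\omega_0>m$ to the end of a Klein–Gordon string of density $\eta>0$. The quadratic Lagrangian of one site is
$$\tfrac12(\dot X^2-\omega_0^2X^2)+\frac\eta2\int_0^\infty\big(\dot u^2-(\partial_yu)^2-m^2u^2\big)\mathrm dy,\qquad u(0)=X .$$
Solving for $u$ gives $g(\zeta)=(\omega_0^2-\zeta+\eta\sqrt{m^2-\zeta})^{-1}$. Hence
$$\rho(\omega)=\frac{2\omega}\pi\,\frac{\eta k}{(\omega_0^2-\omega^2)^2+\eta^2k^2},\qquad k=\sqrt{\omega^2-m^2}.$$
Hypotheses (H1) and (H2) hold. So Thm. 4.1 applies to $F(x)=\lambda x^4$ for all $\lambda,J\ge0$, all $\eta>0$ and every $\nu$.

### 5.2 Anharmonic sites in a Klein–Gordon field

Let $\omega=(-\Delta+m^2)^{1/2}$ on $L^2(\mathbb R^3)$. Let $v$ be a real radial Schwartz function whose Fourier transform does not vanish. Let $X_\alpha$ be the Klein–Gordon field smeared with $v(\cdot-x_\alpha)$, where $x_1,\dots,x_n$ are distinct points. The spectral density of these $n$ vectors is
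$$4\pi k\omega\,|\hat v(k)|^2\,\frac{\sin(k|x_\alpha-x_\beta|)}{k|x_\alpha-x_\beta|},\qquad k=\sqrt{\omega^2-m^2}.$$

It is Hölder continuous. It is positive definite for $k>0$, because distinct plane waves are linearly independent on a sphere. A linear change of $X$ normalizes it and preserves convexity. The modes orthogonal to the cyclic subspace of the $n$ vectors are free.

Therefore $\mathrm d\Gamma(\omega)+F(X_1,\dots,X_n)$ is unitarily equivalent to $\mathrm d\Gamma(\omega)$ plus a constant, for every $F$ satisfying (H3).

## 6 Estimates for finite systems

In this section we draw the consequences of convexity. From now on, constants $C,c$ do not depend on $N$.

### 6.1 Regularization

Call a function *regular* if it is smooth and its derivatives of order at least two are bounded. The next lemma is proved in the Appendix.

**Lemma 6.1.** *i) There are regular convex functions $F_N$, with $0\le F_N\le C(1+|x|)^d$, such that replacing $F$ by $F_N$ in $H_N$ does not change the limits (3.2).*

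*ii) If $\nu=0$, these limits are the correlation functions of the Fock space model in Thm. 4.1 (1).*

We make this replacement once and for all. By convexity, $|\nabla F_N|\le C(1+|x|)^d$. Moreover $0\le V''\le b$ for some $b>0$, which may depend on $N$.

The operator $H_N$ has discrete spectrum and its eigenfunctions are Schwartz functions. This justifies the commutator computations below.

### 6.2 The ground state representation

Omitting the index $N$, we write
$$\Psi_N=\mathrm e^{-U},\qquad\mu=\Psi_N^2\,\mathrm d\varphi,\qquad L=\Psi_N^{-1}H_N\Psi_N,\qquad B=U''.$$
The following lemma is due to Brascamp and Lieb [BL]. We recall its proof.

**Lemma 6.2.** *For all $\varphi$ one has $\omega_N\le B(\varphi)\le\omega_b:=(\omega_N^2+b\gamma^*\gamma)^{1/2}$ on $\mathfrak h_N$.*

*Proof.* Let $\omega'$ be $\omega_N$ or $\omega_b$. The function $\tilde V=\mathcal V-\frac12\langle\varphi,\omega'^2\varphi\rangle$ is convex in the first case and concave in the second.

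Apply $\mathrm e^{-tH_N}$ to $\Psi'=\mathrm e^{-\langle\varphi,\omega'\varphi\rangle/2}$ and let $t\to\infty$. By the Feynman–Kac formula, $\Psi_N/\Psi'$ is an almost everywhere limit of constant multiples of
$$\mathbb E\exp\Big(-\int_0^t\tilde V(\mathrm e^{-s\omega'}\varphi+Z_s)\,\mathrm ds\Big),$$
where $Z$ is the Ornstein–Uhlenbeck process started at $0$. This function of $\varphi$ is log-concave in the first case, by Prékopa's theorem. It is log-convex in the second, by Hölder's inequality. $\square$

Thus Subsect. 2.2 applies to $L$. Differentiating the equation $\frac12\Delta U-\frac12|\nabla U|^2+\mathcal V=E_N$ gives the last two of the componentwise identities
$$L\varphi=\nabla U,\qquad L\nabla U=\nabla\mathcal V,\qquad LB+B^2=\mathcal V''.\tag{6.1}$$

On $L^2(\mu)\otimes\mathfrak h_N$ define the selfadjoint operators
$$T_0=L+\omega_N,\qquad T=L+B(\varphi)\ge T_0.$$
If $Lf=Ef$, differentiation gives $T\nabla f=E\nabla f$. Linear combinations of eigenfunctions are dense in $\mathcal D(L^{1/2})$. Hence for every bounded continuous function $\eta$,
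$$\nabla\eta(L)f=\eta(T)\nabla f,\qquad f\in\mathcal D(L^{1/2}).\tag{6.2}$$

### 6.3 Bounds on the fields

**Lemma 6.3.** *Let $q\in\mathfrak h_N$.*

*i) $\|\varphi(q)\|_{L^r(\mu)}\le C_r|q|_1$ for $r<\infty$.*

*ii) There is a function $\beta(q)$ on $Q_N$ such that, for $\psi=f\Psi_N$,*
$$(q\cdot\nabla f)\Psi_N=\big(\mathrm i\pi(q)+\varphi(\omega_Nq)+\beta(q)\big)\psi,\qquad\|\beta(q)\|_4\le C\int_0^\infty|\gamma\mathrm e^{-\tau\omega_N}q|_1\mathrm d\tau .\tag{6.3}$$

*iii) If $\psi\in\operatorname{Ran}1_{[0,R]}(H_N)$, then*
$$\|\varphi(q)\psi\|\le C_R|q|_1\|\psi\|,\qquad\|\pi(q)\psi\|\le C_R|\omega_Nq|_1\|\psi\|.$$

*Proof.* i) Use the free vacuum as a trial state. Since $V\ge0$, we get $\langle\Psi_N,\mathrm d\Gamma(\omega_N)\Psi_N\rangle\le C|\Lambda_N|$. By translation invariance, the expected number of bosons at each site is bounded. This proves i) for $r=2$. The Lipschitz bound of Subsect. 2.2 gives the other values of $r$.

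ii) By (6.1), the bounded function $y(\tau)=\mathrm e^{-\tau L}\varphi$ satisfies
$$y''-\omega_N^2y=\gamma^*\mathrm e^{-\tau L}V'(X),\qquad y'(0)=-\nabla U.$$
Multiply by $\mathrm e^{-\tau\omega_N}$ and integrate over $\mathbb R_+$. This gives $q\cdot\nabla U=\varphi(\omega_Nq)+\beta(q)$, where
$$\beta(q)=\int_0^\infty(\gamma\mathrm e^{-\tau\omega_N}q)\cdot\mathrm e^{-\tau L}V'(X)\,\mathrm d\tau .$$
By i), each component of $V'(X)$ is bounded in $L^4(\mu)$. This proves (6.3).

iii) This follows from i), ii), (2.1), Hölder's inequality and $\|\nabla f\|^2\le2R\|f\|^2$. $\square$

### 6.4 A commutator estimate

**Lemma 6.4.** *Let $w$ be multiplication by a real function on $\Lambda_N$ with $|w_i-w_j|\le\delta$ for neighbouring sites. Then $\|[B(\varphi),w]\|\le C\delta$ for all $\varphi$.*

*Proof.* Only the nearest-neighbour term of $\mathcal V''$ fails to commute with $w$, so $\|[\mathcal V'',w]\|\le C\delta$. By (6.1), the bounded matrix function $A=[B,w]$ satisfies
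$$\mathcal SA:=LA+BA+AB=[\mathcal V'',w].$$
The operator $\mathcal S$ is selfadjoint on matrix-valued $L^2$ functions, and $\mathcal S\ge2m$. Thus $A=\int_0^\infty\mathrm e^{-t\mathcal S}[\mathcal V'',w]\,\mathrm dt$.

In the norm $\sup_\varphi\|A(\varphi)\|$, the map $\mathrm e^{-tL}$ is a contraction, and $A\mapsto\mathrm e^{-tB}A\mathrm e^{-tB}$ has norm at most $\mathrm e^{-2mt}$. By Trotter's formula, $\mathrm e^{-t\mathcal S}$ has norm at most $\mathrm e^{-2mt}$ as well. $\square$

### 6.5 Factorization of the Hessian

Let $\mathfrak k=\ell^2(\Lambda_N;\mathbb C^n)$. Define $K:\mathfrak h_N\to\mathcal X\otimes\mathfrak k$ by $(Kh)(\tau)=\gamma\mathrm e^{-\tau\omega_N}h$. Its adjoint $K^*$ is defined on $\mathcal X'\otimes\mathfrak k$. We set
$$\mathcal G_\infty=\gamma R_\infty(\omega_N)\gamma^*,\qquad\mathcal G_\lambda=\mathcal G_\infty+K(\omega_N+\lambda)^{-1}K^*=\int R_\lambda(\omega_N(\omega))\otimes\rho(\omega)\,\mathrm d\omega .\tag{6.4}$$
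These operators act in the same way at each site.

**Proposition 6.5.** *There is a bounded continuous family of operators $\Xi(\varphi):\mathfrak h_N\to L^2(\mathbb R_+;\mathfrak k)$ such that $B-\omega_N=K^*\Xi$ and*
$$\langle\Xi h,\ Kh-\mathcal G_\infty\Xi h\rangle\in[0,\infty),\qquad h\in\mathfrak h_N.\tag{6.5}$$

*Proof.* The number $\langle h,\omega_bh\rangle$ is the minimum of
$$\int_0^\infty\big(\|y'\|^2+\|\omega_Ny\|^2+b\|\gamma y\|^2\big)\mathrm d\tau$$
over $y\in H^1$ with $y(0)=h$. Write $y=\mathrm e^{-\tau\omega_N}h-y_0$ with $y_0\in H_0^1$. We obtain
$$\langle h,(\omega_b-\omega_N)h\rangle=\min_{y_0}\big(\|y_0'\|^2+\|\omega_Ny_0\|^2+b\|Kh-\gamma y_0\|^2\big)=\langle Kh,(\mathcal G_\infty+b^{-1})^{-1}Kh\rangle,$$
with norms taken in $L^2(\mathbb R_+)$.

Put $Y=(\mathcal G_\infty+b^{-1})^{-1/2}K$. By Lemma 6.2, $0\le B-\omega_N\le Y^*Y$. Hence $B-\omega_N=Y^*ZY$ with $0\le Z\le1$, where $Z=(Y^+)^*(B-\omega_N)Y^+$ and $Y^+$ is the pseudo-inverse of $Y$.

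Set $\Xi=(\mathcal G_\infty+b^{-1})^{-1/2}ZY$. Then $K^*\Xi=B-\omega_N$, and
$$\langle\Xi h,Kh\rangle=\langle Yh,ZYh\rangle\ge\|ZYh\|^2\ge\langle\Xi h,\mathcal G_\infty\Xi h\rangle.\qquad\square$$

Note that $b$ does not appear in (6.5).

## 7 The infinite system

We realize the infinite system inside the Hilbert ultraproduct of the spaces $L^2(Q_N)$. This is the space of bounded sequences $(\psi_N)$ with scalar product $\lim_N\langle\psi_N,\psi_N'\rangle$, modulo null sequences.

A vector has *bounded energy* if it is represented by a sequence $\psi_N\in\operatorname{Ran}1_{[0,R]}(H_N)$ for some $R$. We always use such representatives. Let $\hat{\mathcal H}$ be the closure of the set of these vectors.

The operators $\mathrm e^{-\mathrm itH_N}$ induce a strongly continuous unitary group $\mathrm e^{-\mathrm itH}$ on $\hat{\mathcal H}$. For $\eta\in C_c(\mathbb R)$, the operators $\eta(H_N)$ induce $\eta(H)$. In particular, a vector has bounded energy if and only if its spectral support for $H$ is compact. The vector $\Psi=(\Psi_N)$ satisfies $H\Psi=0$, and $H\ge m$ on $\Psi^\perp$.

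**Proposition 7.1.** *The operators $W_N(h)$ induce a regular representation $W$ of the CCR on $\hat{\mathcal H}$. If $\psi,\psi'$ have bounded energy, then $\psi\in\mathcal D(\Phi(h))$ and*
$$\|\Phi(h)\psi\|\le C_R|\omega^{1/2}h|_1\|\psi\|,\qquad\langle\psi',\Phi(h)\psi\rangle=\lim_N\langle\psi_N',\Phi_N(h)\psi_N\rangle.\tag{7.1}$$

*Proof.* For $p,q\in Q_N$ and $W=\mathrm e^{\mathrm i(\varphi(p)+\pi(q))}$ we have
$$W^*H_NW=H_N+\pi(p)+\tfrac12\|p\|^2+\mathcal V(\varphi-q)-\mathcal V(\varphi).\tag{7.2}$$
For fixed $h$, only finitely many sites enter the difference of potentials. So Lemma 6.3 and (2.1) give
$$\sup_N\ \sup_{|s|\le1}\|H_NW_N(sh)\psi_N\|<\infty.\tag{7.3}$$
Hence $W_N(h)$ preserves $\hat{\mathcal H}$. The Weyl relations hold in the limit because $P_N\to1$.

By Lemma 6.3 iii), $\|(W(sh)-1)\psi\|\le C_R|s|\,|\omega^{1/2}h|_1\|\psi\|$. This gives regularity and the first part of (7.1). The second part follows from the inequality
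$$|\langle\psi',(\mathrm e^{\mathrm is\Phi}-1-\mathrm is\Phi)\psi\rangle|\le\tfrac12s^2\|\Phi\psi'\|\|\Phi\psi\|,$$
applied to $\Phi=\Phi_N(h)$. $\square$

Let $\mathcal H\subset\hat{\mathcal H}$ be the cyclic subspace of $\Psi$ for the $W(h)$ and $\mathrm e^{\mathrm itH}$. Then (3.2) holds.

**Lemma 7.2.** *The vectors*
$$\chi=\eta_1(H)W(h_1)\cdots\eta_k(H)W(h_k)\Psi,\qquad\eta_i\in C_c(\mathbb R),\quad h_i\in\mathfrak d\ \text{real},\tag{7.4}$$
*are total in $\mathcal H$.*

*Proof.* Their closed span contains $\Psi$. It is invariant under $\mathrm e^{\mathrm itH}$ and under $W(h)$ for real $h$. By (7.2),
$$\mathrm e^{-\mathrm i\varphi(p)/s}\,\mathrm e^{\mathrm isH_N}\,\mathrm e^{\mathrm i\varphi(p)/s}=\mathrm e^{\mathrm i\|p\|^2/2s}\,\mathrm e^{\mathrm i(sH_N+\pi(p))}.$$
Take $p=P_N\omega^{-1/2}h$ with $h\in\mathfrak d$ real. For $\psi$ of bounded energy, Duhamel's formula and (7.3) give
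$$\|(\mathrm e^{\mathrm i(sH_N+\pi(p))}-\mathrm e^{\mathrm i\pi(p)})\psi_N\|\le C|s|.$$
Letting $N\to\infty$ and then $s\to0$, we see that the span is invariant under $W(\mathrm ih)$. By the Weyl relations it is invariant under all Weyl operators. $\square$

## 8 Scattering theory

We treat the limit $t\to+\infty$. The limit $t\to-\infty$ follows by complex conjugation, which commutes with $H_N$ and sends $W_N(h)$ to $W_N(-\bar h)$.

### 8.1 Asymptotic fields

**Proposition 8.1.** *The limits $W^+(h)$ exist, form a regular representation of the CCR on $\mathcal H$, and satisfy*
$$\mathrm e^{\mathrm isH}W^+(h)\mathrm e^{-\mathrm isH}=W^+(h_{-s}).\tag{8.1}$$
*If $\psi$ has bounded energy, then $\psi\in\mathcal D(a^+(h))$ and*
$$a^+(h)\psi=\lim_{t\to\infty}\mathrm e^{\mathrm itH}a(h_t)\mathrm e^{-\mathrm itH}\psi.\tag{8.2}$$

*Proof.* Put $q(t)=\omega^{-1/2}\operatorname{Im}h_t$, and take $N$ so large that $h$ is supported in $\Lambda_N$. The Heisenberg derivative of $\Phi_N(h_t)$ is multiplication by
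$$G_t(\varphi)=\varphi\big(P_N(\omega^2-\omega_N^2)q(t)\big)-\gamma q(t)\cdot V'(\gamma\varphi).$$
The Heisenberg derivative of $W_N(sh_t)$ is therefore
$$\mathrm iW_N(sh_t)\int_0^sG_t(\varphi-rP_Nq(t))\,\mathrm dr.$$
Let $\psi$ have bounded energy and let $|s|\le1$. By Lemma 6.3 and (2.1),
$$\Big\|\frac{\mathrm d}{\mathrm dt}\mathrm e^{\mathrm itH_N}W_N(sh_t)\mathrm e^{-\mathrm itH_N}\psi_N\Big\|\le C|s|\big(N^{-1}+|\gamma q(t)|_1\big).$$
The function $\gamma q(t)=\operatorname{Im}\int\mathrm e^{-\mathrm it\omega}\omega^{-1/2}\rho h\,\mathrm d\omega$ decreases rapidly.

Integrate in $t$ and take $\lim_N$. We find that
$$s^{-1}\big(\mathrm e^{\mathrm itH}W(sh_t)\mathrm e^{-\mathrm itH}-1\big)\psi$$
converges as $t\to\infty$, uniformly in $0<|s|\le1$. This proves the existence of $W^+(h)$. The Weyl relations and (8.1) follow. The uniformity allows us to exchange the limits $s\to0$ and $t\to\infty$, which gives regularity and (8.2). $\square$

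### 8.2 Wave operators

**Lemma 8.2.** *Let $\mathcal H_1\subset\mathcal H$ be a nonzero closed subspace invariant under $\mathrm e^{\mathrm itH}$ and $W^+$. Let $E$ be the bottom of the spectrum of $H$ on $\mathcal H_1$. Then every $\psi\in\mathcal H_1$ with spectral support in $[E,E+m/2]$ is a vacuum for $W^+$.*

*Proof.* Let $\psi'\in\mathcal H_1$ have bounded energy. By (8.1),
$$\langle\mathrm e^{-\mathrm isH}\psi',a^+(h)\mathrm e^{-\mathrm isH}\psi\rangle=\langle\psi',a^+(\mathrm e^{\mathrm is\omega}h)\psi\rangle .$$
The left side is a bounded function of $s$ with frequencies in $[-m/2,\infty)$.

By (7.1) and (8.2), the antilinear form $h\mapsto\langle\psi',a^+(h)\psi\rangle$ is bounded on the elements of $\mathfrak d$ with a fixed compact support. So the right side equals $\langle\mathrm e^{\mathrm is\omega}h,k\rangle$ for some $k\in\mathfrak h$, and its frequencies lie in $(-\infty,-m]$.

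Both sides therefore vanish. Since $a^+(h)\psi\in\mathcal H_1$, we get $a^+(h)\psi=0$. $\square$

In particular, $\Psi$ is a vacuum. Subsect. 2.1 and (8.1) now give the following.

**Proposition 8.3.** *The formula $\Omega^+W_{\rm F}(h)\Omega_{\rm F}=W^+(h)\Psi$ defines an isometry $\Omega^+:\Gamma(\mathfrak h)\to\mathcal H$. It intertwines $W_{\rm F}$ with $W^+$, and $\mathrm d\Gamma(\omega)$ with $H$.*

## 9 Propagation estimates

In this section we show that the evolution generated by $T$ is asymptotically given by $T_0$. We use the dual norms
$$\|\xi\|_-=\|(1+L)^{-1/2}\xi\|_{L^2(\mu)\otimes\mathcal X'\otimes\mathfrak k},\qquad\|y\|_+=\|(1+L)^{1/2}y\|_{L^2(\mu)\otimes\mathcal X\otimes\mathfrak k}.$$

### 9.1 One-particle estimates

The Wiener condition enters through the next lemma, which is proved in the Appendix.

**Lemma 9.1.** *For every $R>0$ there are $c,\kappa,\epsilon_0>0$ with the following property. If $0<\epsilon\le\epsilon_0$, $N\ge N_0(R,\epsilon)$ and $\ell\ge-R$, then*
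$$(\operatorname{Re}+\kappa\operatorname{Im})\langle\xi,\mathcal G_{\ell-\mathrm i\epsilon}\xi\rangle\ge\frac c{1+|\ell|}\|\xi\|^2_{\mathcal X'\otimes\mathfrak k}.$$
*For $\ell\ge0$ the inequality also holds with $\epsilon=0$, for all $N$.*

**Lemma 9.2.** *Let $h\in\mathfrak h_N$, and take norms of $Kh$ in $\mathcal X\otimes\mathfrak k$. Then $\|Kh\|\le C\|\omega_N^{1/2}h\|$. Moreover, for $R,\epsilon>0$ and $N\ge N_0(R,\epsilon)$,*
$$\int_0^\infty\mathrm e^{-2\epsilon t}\|K\mathrm e^{-\mathrm it\omega_N}1_{[0,R]}(\omega_N)h\|^2\mathrm dt\le C_R\|h\|^2,\tag{9.1}$$
$$\int_{-\infty}^R\|K(\omega_N-E-\mathrm i\epsilon)^{-1}h\|^2\mathrm dE\le C_R\|h\|^2.\tag{9.2}$$

*Proof.* The first bound follows from $\|\gamma\|=1$ and the formula for $\|e_\omega\|_{\mathcal X}$.

For (9.1), take $N>R$ and $h=1_{[0,R]}(\omega_N)h$. Then $h$ is supported in $\omega\le R+1$, and
$$K\mathrm e^{-\mathrm it\omega_N}h=\int\mathrm e^{-\mathrm it\omega_N(\omega)}\,e_{\omega_N(\omega)}\otimes\rho(\omega)h(\omega)\,\mathrm d\omega .$$
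Replacing the phase by $\mathrm e^{-\mathrm it\omega}$ causes an error of norm at most $C_R|t|N^{-1}\|h\|$. Since $\rho$ is bounded on $(m,R+1]$, Plancherel's theorem bounds the left side of (9.1) by $C_R(1+\epsilon^{-3}N^{-2})\|h\|^2$.

For (9.2), split $h$ at $\omega_N=2R$. The low part is estimated by (9.1) and Plancherel's theorem. For the high part, use the first bound together with $\omega\int_{-\infty}^R(\omega-E)^{-2}\mathrm dE\le2$ for $\omega\ge2R$. $\square$

### 9.2 The smoothness estimate

**Proposition 9.3.** *i) $\|\Xi u\|_-\le C\|(T+1)u\|$ for $u\in\mathcal D(T)$.*

*ii) For every $R>0$ there is $C_R$ such that, for $t>0$ and $N\ge N_0(R,t)$,*
$$\int_0^t\|\Xi\mathrm e^{-\mathrm isT}u\|_-^2\,\mathrm ds\le C_R\|u\|^2,\qquad u\in\operatorname{Ran}1_{[0,R]}(T).$$

*Proof.* Let $z=-1$, or let $z=E+\mathrm i\epsilon$ with $E\in[-1,R+1]$. In the second case, take $\epsilon$ and $N$ as in Lemmas 9.1 and 9.2 for the value $R+1$.

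For $v\in L^2(\mu)\otimes\mathfrak h_N$, set $u=(T-z)^{-1}v$ and $\xi=\Xi u$. Since $T=T_0+K^*\Xi$, we have $u=(T_0-z)^{-1}(v-K^*\xi)$. By (6.4),
$$Ku-\mathcal G_\infty\xi=K(T_0-z)^{-1}v-\mathcal G_{L-z}\xi .$$
Take the scalar product with $\xi$. By (6.5), integrated against $\mu$, the left side gives a nonnegative real number. Hence
$$(\operatorname{Re}+\kappa\operatorname{Im})\langle\xi,\mathcal G_{L-z}\xi\rangle\le(1+\kappa)\|\xi\|_-\|K(T_0-z)^{-1}v\|_+ .$$
The operator $\mathcal G_{L-z}$ is diagonal in the spectral decomposition of $L$. We apply Lemma 9.1 on each eigenspace and obtain
$$\|\Xi(T-z)^{-1}v\|_-\le C_R\|K(T_0-z)^{-1}v\|_+ .\tag{9.3}$$

For $z=-1$, the right side is at most $C\|(1+L)^{1/2}\omega_N^{1/2}(T_0+1)^{-1}v\|\le C\|v\|$. This proves i).

Now let $u\in\operatorname{Ran}1_{[0,R]}(T)$ and $\epsilon=\min(\epsilon_0,t^{-1})$. By Plancherel's theorem, the integral in ii) is at most
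$$C\int_{\mathbb R}\|\Xi(T-E-\mathrm i\epsilon)^{-1}u\|_-^2\,\mathrm dE .$$
For $E\in[-1,R+1]$, use (9.3) and then (9.2) on each eigenspace of $L$. This bounds the contribution by $C_R\|(1+L)^{1/2}u\|^2$, which is at most $C_R(1+R)\|u\|^2$ because $L\le T$. For the other values of $E$, part i) bounds the integrand by $C_R\operatorname{dist}(E,[0,R])^{-2}\|u\|^2$. $\square$

### 9.3 Comparison of the two evolutions

**Proposition 9.4.** *Let $u_N\in\operatorname{Ran}1_{[0,R]}(T)$ be a bounded sequence, and set $u_N(t)=\mathrm e^{-\mathrm itT}u_N$. Then*
$$\lim_{t_1\to\infty}\ \sup_{t\ge t_1}\ \lim_N\|u_N(t)-\mathrm e^{-\mathrm i(t-t_1)T_0}u_N(t_1)\|=0.$$

*Proof.* By Prop. 9.3, the nondecreasing function $I(t)=\lim_N\int_0^t\|\Xi u_N(s)\|_-^2\,\mathrm ds$ is bounded. Put
$$\delta_N=\mathrm e^{\mathrm itT_0}u_N(t)-\mathrm e^{\mathrm it_1T_0}u_N(t_1).$$
Duhamel's formula gives
$$\langle v,\delta_N\rangle=-\mathrm i\int_{t_1}^t\langle K\mathrm e^{-\mathrm isT_0}v,\Xi u_N(s)\rangle\,\mathrm ds .$$
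If $v\in\operatorname{Ran}1_{[0,R']}(T_0)$ and $N$ is large, (9.1) with $\epsilon=1/t$ gives $\int_0^t\|K\mathrm e^{-\mathrm isT_0}v\|_+^2\,\mathrm ds\le C_{R'}\|v\|^2$. Therefore
$$\lim_N\|1_{[0,R']}(T_0)\delta_N\|^2\le C_{R'}\big(I(\infty)-I(t_1)\big).$$
Since $T_0\le T$, we also have $\|1_{(R',\infty)}(T_0)\delta_N\|^2\le4R\|u_N\|^2/R'$. Choose first $R'$ and then $t_1$ large. $\square$

## 10 Asymptotic completeness

We first show that the gradients of a total set of vectors do not escape to infinity in $\mathfrak h$ as $N\to\infty$. We then use Prop. 9.4 to show that an asymptotic vacuum has zero energy.

### 10.1 Tight sequences

A bounded sequence $u_N\in L^2(\mu_N)\otimes\mathfrak h$ is *tight* if the following holds for every $\delta>0$. There are finitely many $h_i\in\mathfrak d$ and bounded sequences $g_{i,N}\in L^2(\mu_N)$ such that
$$\lim_N\Big\|u_N-\sum_ig_{i,N}\otimes h_i\Big\|\le\delta .$$
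Tight sequences form a subspace, closed for the seminorm $\lim_N\|\cdot\|$. They have the following properties.

(a) Uniformly bounded operators on the first factor preserve tightness.

(b) Let $A_N$ be operators from a fixed Hilbert space to $\mathfrak h$ which converge in norm to a compact operator. Then $(1\otimes A_N)\xi_N$ is tight for every bounded sequence $\xi_N$.

(c) Let $f(\ell,\omega)$ and $\partial_\omega f$ be bounded and continuous on $[0,\infty)\times[m,\infty)$. Then $f(L,\omega_N)$ preserves tightness.

For (c), apply $f(L,\omega_N)$ to $g\otimes h$, and approximate $f$ by step functions of $\omega$ on the support of $h$.

**Lemma 10.1.** *If $u_N\in L^2(\mu_N)\otimes\mathfrak h_N$ is tight and $\eta\in C_c(\mathbb R)$, then $\eta(T)u_N$ is tight.*

*Proof.* By the Stone–Weierstrass theorem it suffices to treat $u'=(T+1)^{-1}u$. We omit the index $N$ on vectors.

Let $w_k(j)=\max(0,1-|j|_\infty/k)$. By Lemma 6.4, for $N>k$,
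$$\|(1-w_k)u'\|\le\|(1-w_k)u\|+Ck^{-1}\|u\|.$$
Since $u$ is tight, $\lim_N\|(1-w_k)u'\|\to0$ as $k\to\infty$. It remains to show that $w_ku'$ is tight for fixed $k$. We have
$$w_ku'=(T_0+1)^{-1}w_ku-f(L,\omega_N)A_N(1+L)^{-1/2}\Xi u',$$
where
$$f(\ell,\omega)=\frac{(1+\ell)^{1/2}\omega^{1/2}}{1+\ell+\omega},\qquad A_N=\omega_N^{-1/2}K^*w_k .$$

The first term is tight by (c). By Prop. 9.3 i), $(1+L)^{-1/2}\Xi u'$ is bounded in $L^2(\mu)\otimes\mathcal X'\otimes\mathfrak k$.

The operator $A_N$ involves a fixed finite set of sites. At each of them it is a multiple of the map
$$\xi\mapsto\Big(\omega\mapsto\omega_N(\omega)^{-1/2}\langle e_{\omega_N(\omega)},\xi\rangle\Big).$$
The function $\omega\mapsto\omega^{-1/2}e_\omega\in\mathcal X$ is bounded and continuous on $[m,\infty)$, and $\rho$ is integrable. By dominated convergence, $A_N$ converges in Hilbert–Schmidt norm. So the second term is tight by (b) and (c). $\square$

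**Lemma 10.2.** *Let $\chi=(k_N\Psi_N)$ be a vector of the form (7.4), with its natural representative. Then $\nabla k_N\in\operatorname{Ran}1_{[0,R]}(T)$ for some $R$, and $\mathrm e^{-\mathrm itT}\nabla k_N$ is tight for every $t$.*

*Proof.* We argue by induction on the number of factors, starting from $\nabla1=0$. For $p=P_N\omega^{1/2}h$ with $h\in\mathfrak d$ real,
$$\nabla(\mathrm e^{\mathrm i\varphi(p)}f)=\mathrm e^{\mathrm i\varphi(p)}(\nabla f+\mathrm if\otimes p).$$
By (a), a factor $W_N(h)$ preserves tightness of the gradient. By (6.2) and Lemma 10.1, so does a factor $\eta(H_N)$. The factor $\mathrm e^{-\mathrm itT}$ can be absorbed in $\eta_1$. The spectral condition follows from (6.2). $\square$

### 10.2 Asymptotic vacua

**Theorem 10.3.** *Let $\psi\in\mathcal H$ be a vacuum for $W^+$ with bounded energy. Then $\psi\in\mathbb C\Psi$.*

*Proof.* Write $\psi=(f_N\Psi_N)$, and let $\chi=(k_N\Psi_N)$ be as in (7.4). Put $f_N(t)=\mathrm e^{-\mathrm itL}f_N$ and $u_N(t)=\mathrm e^{-\mathrm itT}\nabla k_N$. By (6.2), for every $t$,
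$$2\langle\psi,H\chi\rangle=\lim_N\langle\nabla f_N(t),u_N(t)\rangle.\tag{10.1}$$
The norms $\|\nabla f_N(t)\|$ are bounded uniformly in $N$ and $t$.

Fix $\delta>0$. By Prop. 9.4 there is $t_1$ such that, for all $t\ge t_1$,
$$\lim_N\|u_N(t)-\mathrm e^{-\mathrm i(t-t_1)T_0}u_N(t_1)\|\le\delta .$$
By Lemma 10.2, $u_N(t_1)$ is approximated within $\delta$ by a finite sum of terms $g_N\otimes h$ with $h\in\mathfrak d$. Since $\langle u_N(t_1),Lu_N(t_1)\rangle$ is bounded, we may assume that $g_N\in\operatorname{Ran}1_{[0,R']}(L)$ for some $R'$, at the cost of another $\delta$.

Consider one such term, and put $s=t-t_1$. For fixed $t$, we may replace $\mathrm e^{-\mathrm is\omega_N}h$ by $h_s$ in the limit $N\to\infty$. The contribution of this term to (10.1) then has modulus
$$\lim_N\big|\langle\mathrm e^{-\mathrm isL}g_N,\ q\cdot\nabla f_N(t)\rangle\big|,\qquad q=P_N\overline{h_s}.$$
We estimate it by (6.3). From the definition of $\Phi_N$,
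$$\mathrm i\pi(q)+\varphi(\omega_Nq)=\Phi_N(\omega^{1/2}h_s)+\mathrm i\Phi_N(\mathrm i\omega^{1/2}h_s)+\varphi\big(P_N(\omega_N-\omega)\overline{h_s}\big).$$
By Lemma 6.3 iii), the last term contributes $O(N^{-1})$. Using (7.1) for the first two terms, and (2.1) for $\beta(q)$, we bound the modulus by
$$C\,\|a(\omega^{1/2}h_s)\mathrm e^{-\mathrm itH}\psi\|+C\int_0^\infty|\gamma\mathrm e^{-\tau\omega}h_s|_1\,\mathrm d\tau ,$$
where $C$ does not depend on $t$.

Let $t\to\infty$. By (8.2), the first term tends to $C\|a^+(\omega^{1/2}h_{-t_1})\psi\|=0$. The second tends to $0$ by the Riemann–Lebesgue lemma and dominated convergence.

Hence $|\langle\psi,H\chi\rangle|\le C\delta$, with $C$ independent of $\delta$. By Lemma 7.2, $H\psi=0$. Since $H\ge m$ on $\Psi^\perp$, the theorem follows. $\square$

### 10.3 Asymptotic completeness

**Theorem 10.4.** *$\operatorname{Ran}\Omega^+=\mathcal H$.*

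*Proof.* The subspace $\mathcal H_1=\mathcal H\ominus\operatorname{Ran}\Omega^+$ is invariant under $\mathrm e^{\mathrm itH}$ and $W^+$. Suppose it is not zero. By Lemma 8.2 it contains a nonzero vacuum of bounded energy. By Thm. 10.3 this vector is a multiple of $\Psi$, which belongs to $\operatorname{Ran}\Omega^+$. This is a contradiction. $\square$

## A Appendix

### A.1 Proof of Lemma 9.1

It suffices to consider one site, and we may assume $R\ge m$. Put $\lambda=\ell-\mathrm i\epsilon$.

We use two elementary facts. First, $\int_m^{m+1}\rho\,\mathrm d\omega$ is positive definite, and $\omega_N(\omega)\in[m,m+1]$ on this interval. Second, if a positive definite quadratic form is at most $C\|y\|_{\mathcal X}^2$, then its inverse is at least $C^{-1}\|\xi\|_{\mathcal X'}^2$.

*Case 1: $\ell\ge-m/2$.* Let $0\le\epsilon\le m/2$ and $\omega\ge m$. Then
$$\operatorname{Im}(\omega+\lambda)^{-1}\ge0,\qquad\operatorname{Re}(\omega+\lambda)^{-1}\ge\tfrac12(\omega+\ell)^{-1}.$$
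By (2.2), $\operatorname{Im}R_\lambda(\omega)\ge0$ and $\operatorname{Re}R_\lambda(\omega)\ge\frac12(D_\ell+\omega^2)^{-1}\ge0$.

For $\omega\le m+1$, the form of $D_\ell+\omega^2$ is at most $C(1+|\ell|)\|y\|_{\mathcal X}^2$. Integrating in (6.4) proves the claim for every $\kappa\ge0$ and every $N$.

*Case 2: $-R\le\ell\le-m/2$.* Let $\Pi_\lambda$ have kernel $-2\lambda\mathrm e^{\lambda(\tau+\tau')}$, and define $R_\lambda^{\rm c}$ by
$$R_\lambda(\omega)=R_\lambda^{\rm c}(\omega)+(\omega^2-\lambda^2)^{-1}\Pi_\lambda .$$
The kernel of $R^{\rm c}_\lambda(\omega)-R_\infty(\omega)$ is
$$\frac1{\omega+\lambda}\Big(\mathrm e^{-\omega(\tau+\tau')}+\frac{2\lambda}{\omega-\lambda}\mathrm e^{\lambda(\tau+\tau')}\Big).$$
The bracket vanishes at $\omega=-\lambda$. So this operator is holomorphic in $(\omega,\lambda)$ for $\operatorname{Re}\omega>0>\operatorname{Re}\lambda$, with values in $B(\mathcal X',\mathcal X)$. Its $\lambda$-derivative stays bounded as $\omega\to+\infty$, because $\|e_\omega\|_{\mathcal X}^2=O(\omega)$. Hence
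$$R^{\rm c}_\lambda(\omega)=R^{\rm c}_\ell(\omega)+O(\epsilon),\qquad\Pi_\lambda=\Pi_\ell+O(\epsilon)$$
in $B(\mathcal X',\mathcal X)$, uniformly in $\omega\ge m$ and in $\ell$.

Since $\ell<0$, the point $\lambda^2$ lies in the upper half-plane. For fixed $\epsilon$, the integral $\int\rho(\omega)(\omega_N(\omega)^2-\lambda^2)^{-1}\mathrm d\omega$ converges to $g(\lambda^2)$ as $N\to\infty$, uniformly in $\ell$. By (H2), $g(\lambda^2)$ is bounded uniformly in $\ell$ and $\epsilon\le 1$. Thus for $N\ge N_0(R,\epsilon)$,
$$\mathcal G_\lambda=\int R_\ell^{\rm c}(\omega_N(\omega))\otimes\rho(\omega)\,\mathrm d\omega+\Pi_\ell\otimes g(\lambda^2)+O(\epsilon).\tag{A.1}$$

By (3.1) and continuity, $\operatorname{Re}g$ is positive definite on $[0,m^2+\delta]$ for some $\delta>0$. The matrix $\operatorname{Im}g$ is nonnegative on $[0,R^2]$ and uniformly positive definite on $[m^2+\delta,R^2]$. So there are $\kappa,c>0$ such that, for small $\epsilon$,
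$$\operatorname{Re}g(\lambda^2)+\kappa\operatorname{Im}g(\lambda^2)\ge c.$$

By Subsect. 2.3, $R^{\rm c}_\ell(\omega)$ is the resolvent $(D_\ell+\omega^2)^{-1}$ restricted to the spectral subspace $D_\ell\ge0$. It is therefore nonnegative, and for $\omega\le m+1$,
$$R_\ell^{\rm c}(\omega)+\Pi_\ell\ge c\,(D_\ell+R^2+1)^{-1}.$$
The form on the right is at least $c\|\xi\|_{\mathcal X'}^2$. So $\operatorname{Re}+\kappa\operatorname{Im}$ of the first two terms in (A.1) is at least $c\|\xi\|^2_{\mathcal X'\otimes\mathfrak k}$. The error term is absorbed if $\epsilon_0$ is small. $\square$

### A.2 Proof of Lemma 6.1

We first prove a convergence statement. Realize a Fock space as $L^2$ of a Gaussian probability space. Let $\omega_k$ and $\omega$ be commuting real one-particle operators, with $m\le\omega_k\le\omega$ and $\omega_k\to\omega$ strongly on $\mathcal D(\omega)$. Let $0\le V_k\to V$ in $L^4$.

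The operator $H=\mathrm d\Gamma(\omega)+V$ is essentially selfadjoint on the intersection of the domains [RS, Thm. X.58], and so is $H^{(k)}=\mathrm d\Gamma(\omega_k)+V_k$. Assume that $H^{(k)}$ has a simple ground state $\Psi^{(k)}>0$, with energy $E^{(k)}$ and gap at least $m$.

*Claim.* $H^{(k)}\to H$ in the strong resolvent sense, $E^{(k)}\to E=\inf\sigma(H)$, and $\Psi^{(k)}$ converges in norm to the ground state of $H$. This ground state is simple, with gap at least $m$.

By Trotter's formula and Nelson's hypercontractive bound, $\mathrm e^{-t_0H}$ and $\mathrm e^{-t_0H^{(k)}}$ are contractions from $L^2$ to $L^4$ for some $t_0=t_0(m)$. The core $\operatorname{Ran}\mathrm e^{-t_0H}$ lies in $L^4\subset\mathcal D(V)$, hence also in $\mathcal D(\mathrm d\Gamma(\omega))$. On this core $H^{(k)}\to H$. This gives strong resolvent convergence and $\limsup E^{(k)}\le E$.

Next, $\|\Psi^{(k)}\|_4\le\mathrm e^{t_0E^{(k)}}$, so Hölder's inequality gives $\|\Psi^{(k)}\|_1\ge c$. Every weak limit point of $\Psi^{(k)}$ is therefore nonzero. It is an eigenvector of $H$ whose eigenvalue is a limit point of $E^{(k)}$. Thus $E^{(k)}\to E$.

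By the uniform gap and [RS, Thm. VIII.24], $H$ has no spectrum in $(E,E+m)$, and the spectral projections for $(-\infty,E+m/2)$ converge strongly. They have rank one, and the claim follows.

*Proof of i).* Let $F^{(k)}$ be a mollification, at scale $1/k$, of the function
$$x\mapsto\inf_y\big(F(y)+k|x-y|^2\big).$$
These functions are regular and convex, satisfy (H3) uniformly, and converge to $F$ locally uniformly.

Fix $N$. The Hamiltonians built with $F^{(k)}$ have gap at least $m$, by Lemma 6.2 and Subsect. 2.2. By the claim, their correlation functions converge to those built with $F$. The convergence is uniform for times and Weyl parameters $(p,q)\in Q_N^2$ in compact sets.

Choose $k(N)$ so that the error is at most $1/N$ for all products with at most $N$ factors, with times and Weyl parameters of size at most $N$. Then $F_N=F^{(k(N))}$ has the required property.

*Proof of ii).* Let $\nu=0$. Realize the finite system on the first factor of $\Gamma(\mathfrak h)=\Gamma(\mathfrak h_N)\otimes\Gamma(\mathfrak h_N^\perp)$ by
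$$\varphi(p)=\Phi_{\rm F}(\omega_N^{-1/2}p),\qquad\pi(q)=\Phi_{\rm F}(\mathrm i\omega_N^{1/2}q),\qquad p,q\in Q_N.$$
Add $\mathrm d\Gamma(\omega_N)$ on the second factor, which does not change the correlation functions. Up to a constant, the Hamiltonian becomes $\mathrm d\Gamma(\omega_N)+F(X^{(N)})$, where $X_\alpha^{(N)}=\Phi_{\rm F}(\omega_N^{-1/2}\gamma^*\mathbf e_\alpha)$.

This operator has gap at least $m$ by the previous step, and $F(X^{(N)})\to F(X)$ in $L^4$. Moreover $W_N(h)\to W_{\rm F}(h)$ strongly. The claim gives the convergence of the correlation functions. The ground state is cyclic because the Fock representation is irreducible. $\square$
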